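\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\cA}{\mathcal{A}}
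\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Random matrix statistics in total variation]{Random matrix statistics in total variation: the limiting profile in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $\Lambda$-distribution of the eigenvalues of a Haar random $n\times n$ matrix in a compact classical group has a Gaussian limit. This is a statement about moments. We strengthen it by computing the total variation distance between that limit and the joint law of all symmetric functions of the eigenvalues of degree at most $m$, with an error that is $o(1)$ uniformly in $m$. The distance is an explicit function of the coefficient of $t^n$ in $\exp\sum_{k\le m}(t^k+t^{-k})/k$. It passes from $0$ to $1$ in a window of relative width $1/\log n$, and throughout this window we find the density of the law to leading order. The proof combines an exact formula for the logarithmic derivative of the density with a holomorphic change of variables on the eigenvalues.
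\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this work we determine how far the eigenvalue statistics of a compact classical group are from their Gaussian limit, for all symmetric functions up to an arbitrary degree at once (Theorem \ref{main.profile}). We then describe the law at the degree where the Gaussian approximation breaks down (Theorem \ref{main.density}). These results strengthen the orthogonal, symplectic, and unitary cases of Howe's theorem \cite[Theorem A]{Howe}.

\subsection{Random matrices}
Let $G$ be one of $U$, $SU$, $O$, $SO$, $\Sp$, and let $M$ be a Haar random $n\times n$ matrix in $G(n)$, with $n$ even for $\Sp$. Howe shows that the (joint) $\sigma$-moment generating function of the eigenvalues converges to $\Exp_\sigma(h_1\overline{h}_1)$ for $U$, to $\Exp_\sigma(h_2)$ for $O$, and to $\Exp_\sigma(e_2)$ for $\Sp$. As explained in \cite[\S4.4]{Howe}, these series encode the Gaussian law of Diaconis and Shahshahani \cite{DS}. To describe it, let $\eta_k$ be $1$ for even $k$ and $0$ for odd $k$, and put
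\[ y_k=\Tr M^k\ \ (U, SU),\qquad y_k=\Tr M^k-\eta_k\ \ (O, SO),\qquad y_k=\Tr M^k+\eta_k\ \ (\Sp).\]
Under the limit law $\gamma$, the $y_k$, $k\ge1$, are independent centered Gaussians with $\E|y_k|^2=k$. They are complex for $U$ and $SU$, and real otherwise.

Let $d_G(n,m)$ be the total variation distance between the laws of $(y_1,\ldots,y_m)$ under Haar measure and under $\gamma$. Every symmetric function of degree at most $m$ is a polynomial in the first $m$ power sums. Thus $d_G(n,m)$ is the largest error that $\gamma$ makes on an event concerning these symmetric functions. Set
\[ v_{n,m}=[t^n]\exp\Big(\sum_{k=1}^m\frac{t^k+t^{-k}}{k}\Big). \]

\begin{maintheorem}[see \S\ref{ss.proofs}]\label{main.profile}
For each $G$, as $n\to\infty$,
\[ \sup_{m\ge1}\big|d_G(n,m)-\cF_G(v_{n,m})\big|\to0. \]
The profiles are as follows, where $N$ and $Z$ are standard real and complex Gaussians and $I_0$ is the modified Bessel function.
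\begin{enumerate}
\item $\cF_{O}(v)=\E\big(1-e^{-v/2}\cosh(\sqrt v\,N)\big)_+$.
\item $\cF_{SO}(v)=\cF_{\Sp}(v)=\operatorname{erf}(\sqrt{v/8})$.
\item $\cF_{U}(v)=\E\big(1-e^{-v}I_0(2\sqrt v\,|Z|)\big)_+$.
\item $\cF_{SU}(v)=\operatorname{erf}(\sqrt v/2)$.
\end{enumerate}
\end{maintheorem}

To locate the transition, let $\gamma_0$ be Euler's constant and put
\[ I(u)=\max_{b\ge0}\Big(bu-2\int_0^b\frac{\cosh t-1}{t}\,dt\Big). \]
Define $m_*=n/u_*$, where $I(u_*)+\frac32\log u_*=\log n+2\gamma_0-\frac12\log 2\pi$.

\begin{maincorollary}\label{main.window}
If $m=m_*\big(1+(t+o(1))/\log n\big)$ with $t\in\mathbb R$, then $d_G(n,m)\to\cF_G(e^t)$. The distance tends to $0$ if and only if $(m/m_*-1)\log n\to-\infty$, and to $1$ if and only if $(m/m_*-1)\log n\to+\infty$. Here $m_*=(\log\log n-1+o(1))\,n/\log n$.
\end{maincorollary}

\begin{remark}
Howe asks about rates of convergence in \cite[Remark 4.4.2]{Howe}. Johansson \cite{J} obtained very fast rates for one fixed linear combination of traces. The problem of finding $d_U(n,m)$ as a function of $m$ is attributed to Sarnak by Johansson and Lambert \cite{JL}. They prove that $d_U(n,m)\to0$ for $m\le c\sqrt n/(\log n)^{1/4}$. Improving on \cite{DSt}, they also prove convergence in Wasserstein distance for $m=o(n^{2/3})$. Courteaut and Johansson \cite{CJ} treat the orthogonal and symplectic groups for $m$ of order at most $n^{1/3}$. For a single trace, see \cite{CJL,Irfan}.

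For the symmetric group, which is the remaining case of \cite[Theorem A]{Howe}, the analogous distance tends to zero exactly when $m=o(n)$ \cite{AT}. It is suggested in \cite{CJ} that traces might behave in the same way. Corollary \ref{main.window} shows that they do not.
\end{remark}

\begin{remark}
The error in Theorem \ref{main.profile} is additive. We do not determine the rate at which $d_G(n,m)$ tends to zero below the window. For small $m$, the bounds of \cite{JL,CJ} give such rates.
\end{remark}

\subsection{The density}
Theorem \ref{main.profile} comes from a description of the law itself. Let $Y(w)$ be the constant multiple of
\[ \exp\sum_{k=1}^m\frac{\overline y_kw^k-y_kw^{-k}}{k} \]
that has mean $1$ under $\gamma$. In the unitary case let $S$ be the coefficient of $w^{-n}$ in $Y(w)$. In the orthogonal case let $S$ be the coefficient of $w^{-n}$ in $Y(w)/(1-w^2)$, expanded in $0<|w|<1$.

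\begin{maintheorem}[see Theorem \ref{thm.density} and \S\ref{ss.proofs}]\label{main.density}
Suppose $v_{n,m}\to v\in(0,\infty)$. Under $\gamma$, the variable $S$ converges in law to $\sqrt v\,Z$ in the unitary case and to $\sqrt v\,N$ in the orthogonal case. Moreover, with $o(1)$ denoting convergence in probability under the reference measure:
\begin{enumerate}
\item On $U(n)$, the density of $(y_1,\ldots,y_m,\det(-M))$ with respect to the product of $\gamma$ and the uniform measure on the circle is
\[ \exp\big(2\Re(\overline{\det(-M)}\,S)-v+o(1)\big). \]
\item On the component $\det(-M)=\varepsilon$ of $O(n)$, the density of $(y_1,\ldots,y_m)$ with respect to $\gamma$ is $\exp(\varepsilon S-v/2+o(1))$.
\end{enumerate}
\end{maintheorem}

The eigenvalues of $\Sp(n)$, together with $1$ and $-1$, are distributed as those of the component $\varepsilon=-1$ of $O(n+2)$. So (2) also covers the symplectic group.

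\begin{remark}
The statistic $S$ was suggested by the first correction term in the determinant identities of Borodin--Okounkov \cite{BO} and Basor--Ehrhardt \cite{BE}. Those identities underlie \cite{JL,CJ}, but we do not use them directly. Instead we estimate the logarithmic derivative of the density, as in Stein's method, which avoids losses exponential in the dimension $m$. One step of our exact formula is the classical expression for Cauchy transforms of orthogonal polynomials as averages of reciprocal characteristic polynomials (cf.\ \cite{BDS}). Complex changes of variables on the eigenvalues are due to Johansson \cite{J}. Ours depends on the configuration, and is chosen so that it translates the first $m$ traces exactly.
\end{remark}

\subsection{Organization}
In \S\ref{s.formula} we prove the exact formula, and in \S\ref{s.shift} we construct the change of variables. In \S\ref{s.score} we combine them to compute the logarithmic derivative of the density. In \S\ref{s.density} we integrate it. In \S\ref{s.profile} we estimate $v_{n,m}$ and deduce the results above.

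\section{An exact formula}\label{s.formula}

In this section we fix notation and prove Proposition \ref{prop.exact}. It expresses the failure of Gaussian integration by parts as a double contour integral containing the factor $w^n$.

\subsection{Setup}
Put $\ell=\log n$ and $u=n/m$. In \S\S\ref{s.formula}--\ref{s.density} we assume $u\log u\asymp\ell$, and we put
\[ s=0.4\log\ell,\qquad B=\ell^{0.52}. \]
A quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$. The constants $C,c>0$ may change from line to line. We write $\oint$ for the integral against $dw/2\pi iw$, taken over the unit circle unless we say otherwise.

We treat two cases together. In each, $e^{i\alpha}=\det(-M)$, and $\delta_z$ is the change in the variables $(y_k)$ and $\alpha$ caused by adding an eigenvalue $z$.
\begin{itemize}
\item[(U)] $M$ is Haar random in $U(n)$, $y_{-k}=\overline y_k$, and $X=(y_1,\ldots,y_m,\alpha)$. Under $\gamma$, the angle $\alpha$ is uniform and independent of the $y_k$. The shift $\delta_z$ adds $z^k$ to $y_k$ and multiplies $e^{i\alpha}$ by $-z$. We put $\omega(w,z)=1$.
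\item[(O)] $M$ is Haar random in the component $e^{i\alpha}=\varepsilon$ of $O(n)$, $y_{-k}=y_k$, and $X=(y_1,\ldots,y_m)$. The shift $\delta_z$ adds $z^k+z^{-k}$ to $y_k$. We put $\omega(w,z)=1/(1-wz)$.
\end{itemize}
We write $\E$ for Haar expectation, $\E_\gamma$ for Gaussian expectation, and $\gamma(X)$ for the Gaussian density of $X$. Let $\partial_k=\partial/\partial y_k$. In case (O) we have $\partial_{-k}=\partial_k$ and $\partial_\alpha=0$. For $\varphi(w)=\sum\varphi_kw^k$, set
\[ c_k=y_k-|k|\partial_{-k},\qquad \cC(\varphi)=\sum_{k\ne0}\sgn(k)\varphi_kc_k-i\varphi_0\partial_\alpha. \]
If $\varphi$ is holomorphic on the annulus $|\log|w||\le t/m$, let $\|\varphi\|_t$ be the sum of the averages of $|\varphi|$ over the two boundary circles. We write $\overline\varphi(w)=\overline{\varphi(1/\overline w)}$.

\begin{lemma}\label{lem.laplace}
If $H=\sum g_ky_k$ is real and the $g_k$ decay geometrically, then
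\[ \E e^H\le\exp\Big(\Var_\gamma H+\sum_{|k|\ge n}|g_k|\Big). \]
\end{lemma}
\begin{proof}
In case (U), Szeg\H o's inequality gives $\E e^H\le e^{\Var_\gamma H/2}$ \cite[Lemma 2.3]{JL}. For case (O) we use the following fact \cite{Rains}: the eigenangles of $U(n-1)$, folded onto $[0,\pi]$, are distributed as the union of the nontrivial eigenangles of independent matrices from the two components of $O(n)$. By case (U), the product of the two values of $\E e^H$ is therefore at most $e^{\Var_\gamma H}$. Bound one factor below by Jensen's inequality, using that $|\E y_k|\le1$ for all $k$ and $\E y_k=0$ for $|k|<n$.
\end{proof}

Let $E(w)=\det(1-wM^{-1})$ and $E^*(w)=\det(1-M/w)=e^{i\alpha}w^{-n}E(w)$. For fixed $p$, the lemma gives $\|E(w)^{\pm1}\|_p\le C(1-|w|)^{-C}$ when $|w|<1$. For $|z|=1$ we have $|E(z)|\le2|E(e^{-1/n}z)|$, so $\|E(z)\|_p\le n^C$.

For a linear form $L$ in the $y_k$, write $\wick{e^L}=e^L/\E_\gamma e^L$. Put
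\[ L_{w,z}=\sum_{k\ge1}\frac{y_{-k}w^k-y_kz^{-k}}{k},\qquad R_{w,z}=\frac{E^*(z)}{E(w)\,(1-w/z)\,\omega(w,w)}. \]
Taking logarithms shows that $R_{w,z}=\wick{e^{L_{w,z}}}$ for $|w|<1<|z|$. Split $L=L^\lo+L^\hi$ into the terms with $k\le m$ and $k>m$, and split $R=R^\lo R^\hi$ accordingly. Then $R^\lo_{w,z}$ is defined for all nonzero $w,z$, and
\[ Y(w)=R^\lo_{w,w},\qquad S=\oint_{|w|=e^{-s/m}}w^n\omega(w,w)Y(w). \]
We put $\Xi=2\Re(e^{-i\alpha}S)$ in case (U), and $\Xi=\varepsilon S$ in case (O).

\begin{definition}
A function $F$ of $X$ is \emph{tame} if $F=F_0\exp(\lambda_0+\sum_{0<|k|\le m}\lambda_ky_k)$, where $|\lambda_0|+\sum|k||\lambda_k|^2\le C\ell$ and the partial derivatives of $F_0$ of each order $j\ge0$ are bounded by $n^{C_j}$. A function $Q$ is \emph{admissible} if $Q=\wick{\exp(aL^\hi_{w,z})}$ with $-1\le a\le1$ and $|w|,|z|^{-1}\le e^{-(s-1)/m}$.
\end{definition}

Both classes are closed under complex conjugation. By Lemma \ref{lem.laplace}, their members have $L^p$ norms $n^{O(1)}$ for fixed $p$. Our estimates are uniform in $Q$, and in $F$ once the constants in the definition are fixed.

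\subsection{The formula}
Let $\kappa$ be a polynomial in $\zeta^{-1}$ of degree less than $n$ with $\kappa(1)=1$, and put $K(\zeta)=\kappa(\zeta)/(1-\zeta)$.

\begin{proposition}\label{prop.exact}
Let $\Phi=QF$ with $Q$ admissible and $F$ tame, and suppose $\|\varphi\|_t\le1$ for some $t\ge1$. For $0<r<1$ put
\[ \cA_r(\varphi,\Phi)=\oint\!\!\oint\varphi(w)w^nK(rw/z)\,\omega(rw,z)\,\E\big[R_{rw,z}\cdot(e^{-i\alpha}\Phi)(y+\delta_z-\delta_w)\big]. \]
Then $\cA=\lim_{r\to1}\cA_r$ exists, $|\cA-\cA_r|\le n^C(1-r)$, and
\begin{equation}\label{eq.exact}
\E[\cC(\varphi)\Phi]=\cA(\varphi,\Phi)-\overline{\cA(\overline\varphi,\overline\Phi)}.
\end{equation}
\end{proposition}
\begin{proof}
Let $\tilde M$ be Haar random of size $n+1$ in case (U), and of size $n+2$ with $\det(-\tilde M)=\varepsilon$ in case (O). Write $\tilde y$ for its variables. Call an eigenvalue \emph{free} unless it is an eigenvalue $\pm1$ forced in case (O). For a free eigenvalue $z$, let $\tilde M_z$ be obtained by deleting $z$, and also $z^{-1}$ in case (O). Let $E_z$ be the corresponding polynomial $E$. Weyl's integration formula gives
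\begin{equation}\label{eq.weyl}
\E\sum_{z\text{ free}}f(z,\tilde M_z)=\oint\E\big[|E(z)|^2f(z,M)\big].
\end{equation}
Indeed, the ratio of the two Weyl densities is proportional to $|E(z)|^2$, and $\oint\E|E(z)|^2$ equals the number of free eigenvalues of $\tilde M$.

Put $P(w)=\omega(w,w)\det(1-w\tilde M^{-1})$. The function $1/P$ has simple poles at the free eigenvalues and is $O(w^{-n})$ at infinity. Hence
\[ \frac1{P(w)}=\sum_{z\text{ free}}\frac{1}{(1-w/z)E_z(z)}=\sum_{z\text{ free}}\frac{K(w/z)}{E_z(z)}. \]
The second equality holds because the vanishing at infinity gives $\sum_z z^j/E_z(z)=0$ for $1\le j<n$. By \eqref{eq.weyl},
\[ \E[\Psi(\tilde y)/P(rw)]=\oint K(rw/z)\,\E[E^*(z)\Psi(y+\delta_z)]. \]
Take $\Psi=(e^{-i\alpha}\Phi)(\tilde y-\delta_w)/P(rw)$. When $\tilde y=y+\delta_z$ we have $E^*(z)/P(rw)=\omega(rw,z)R_{rw,z}$, so
\begin{equation}\label{eq.big}
\cA_r(\varphi,\Phi)=\oint\varphi(w)w^n\,\E\big[P(rw)^{-2}(e^{-i\alpha}\Phi)(\tilde y-\delta_w)\big].
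\end{equation}
By Lemma \ref{lem.laplace} and Cauchy's estimate, the $j$th Taylor coefficient of $P^{-2}$ has $L^2$ norm at most $C(j+1)^C$. The rest of the integrand is smooth in $w$, and each of its derivatives has $L^2$ norm $n^{O(1)}$. So $\cA_r=\sum_ja_jr^j$ with $|a_j|\le n^C(j+1)^{-3}$. This gives the first two claims.

Let $\mathsf k$ be the rational function that equals $|P|^{-2}$ on the unit circle. For $|w|=1$, the functional equation gives
\[ \mathsf k(rw)=-r^{n'}w^n\,P(rw)^{-2}\cdot(e^{-i\alpha})(\tilde y-\delta_w), \]
where $n'$ is $n+1$ in case (U) and $n$ in case (O). Also $\mathsf k(w/r)=\overline{\mathsf k(rw)}$. Near a free eigenvalue $z$, write $\mathsf k(w)=\mathsf k_z(w)/|1-w/z|^2$. With $D=w\,d/dw$, every smooth function $g$ on the circle satisfies
\[ \lim_{r\to1}\oint g(w)\big(\mathsf k(rw)-\mathsf k(w/r)\big)=\sum_{z\text{ free}}D(g\mathsf k_z)(z). \]
Take $g(w)=\varphi(w)\Phi(\tilde y-\delta_w)$. By \eqref{eq.big}, the expectation of the left side is minus the right side of \eqref{eq.exact}.

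To compute the expectation of the right side, restrict to configurations whose free eigenvalues are more than $\epsilon$ apart, and in case (O) more than $\epsilon$ from $\pm1$. Apply \eqref{eq.weyl} and let $\epsilon\to0$. The resulting integral in $z$ is a principal value. Here $\mathsf k_z(w)$ equals $|E(w)|^{-2}$ in case (U), and $|1-w^2|^2|1-wz|^{-2}|E(w)|^{-2}$ in case (O). In both cases
\[ \mathsf k_z(z)=|E(z)|^{-2},\qquad (D\log\mathsf k_z)(z)=\sum_{k\ne0}\sgn(k)y_{-k}z^k, \]
the second identity holding as principal value distributions. Since $\oint D\varphi=0$, the expectation is
\[ \oint\varphi(z)\,\E\Big[\sum_{k\ne0}z^k\big(\sgn(k)y_{-k}-k\partial_k\big)\Phi+i\partial_\alpha\Phi\Big]=-\E[\cC(\varphi)\Phi].\qedhere \]
\end{proof}

\section{Shifting the traces}\label{s.shift}

We want to move the contours in Proposition \ref{prop.exact} so that $w^n$ becomes small. The obstacle is that $F(X+\delta_z-\delta_w)$ is not holomorphic in $z$ and $w$. In this section we remove that shift by a change of variables which is holomorphic in its parameters.

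\subsection{Typical configurations}
Let $\Omega(B)$ be the set of configurations of eigenvalues for which
\[ \Big|\sum_{k=1}^jy_ke^{ikx}\Big|\le B(j+j^2/m)\qquad\text{for all $j\ge1$ and $x\in\mathbb R$}, \]
and put $\Omega=\Omega(B)$. The supremum over $x$ is controlled by $O(j)$ values of $x$. Thus Lemma \ref{lem.laplace} gives
\begin{equation}\label{eq.bad}
\mathbb P\big(\Omega(B/2)^c\big)\le\sum_{j\ge1}Cje^{-cB^2(1+j/m)^2}\le e^{-c\ell^{1.04}}.
\end{equation}
Testing against the Fej\'er kernel of degree $m$ shows that, on $\Omega$, each arc of length $1/m$ contains $O(u)$ eigenvalues.

We call $w$ and $z$ \emph{close} if $|\log|w||$ and $|\log|z||$ are at most $(s+3)/m$ and $|\arg(w/z)|\le2\ell^{0.2}/m$.

\begin{lemma}\label{lem.local}\hfill
\begin{enumerate}
\item If $|w|,|z|^{-1}\le e^{-1/m}$, then $|L^\hi_{w,z}|\le CB$ on $\Omega$.
\item If $w,z$ are close, then $|\Re L^\lo_{z,w}|\le C\ell^{0.92}$ on $\Omega$.
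\item If $w,z$ are close, then $|1/\E_\gamma e^{L^\lo_{z,w}}|\le n^{1+o(1)}$. If also $|wz|\le e^{-1/m}$, the same bound holds after multiplying by $\omega(w,z)$.
\end{enumerate}
In particular, under the last hypothesis $|\omega(w,z)R^\lo_{z,w}|\le n^{1+o(1)}$ on $\Omega$.
\end{lemma}
\begin{proof}
Part (1) is summation by parts. For (2), note that $L^\lo_{x,x}$ is purely imaginary when $|x|=1$. By Bernstein's inequality, the derivative of $L^\lo_{z,w}$ in $\log z$ is at most $2Bme^{m|\log|z||}$, and similarly for $w$. Moving $z$ and $w$ radially to the circle, and then together, changes $L^\lo_{z,w}$ by $O(B(e^s+\ell^{0.2}))$.

For (3), we have $1/\E_\gamma e^{L^\lo_{z,w}}=\exp\sum_{k\le m}(z/w)^k/k$ in case (U). In case (O) there is an extra factor $\exp(-\sum_{k\le m}(z^{2k}+w^{-2k})/2k)$. For $|\log|\zeta||\le(2s+6)/m$,
\[ \Re\sum_{k\le m}\zeta^k/k=-\log(|1-\zeta|+1/m)+O(e^{2s}), \]
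and $e^{2s}=\ell^{0.8}$. This gives the first bound. For the second, observe that $|1-z^2|+|1-w^{-2}|+1/m\le C\ell|1-wz|$.
\end{proof}

\subsection{The change of variables}
A \emph{current} is a trigonometric polynomial $J=\sum\hat J(k)e^{ikx}$ of degree at most $1.1m$, with complex coefficients, which is odd in case (O). Put $\|J\|=m\|J\|_1$, where norms on the circle use the uniform probability measure. Let $\delta(J)$ be the shift of $X$ that adds $ik\hat J(-k)$ to $y_k$ for $0<|k|\le m$, and adds $\hat J(0)$ to $\alpha$. For complex eigenangles $\theta_j$ we define $y_k$ by the same formula in terms of $\sum_je^{ik\theta_j}$, for both signs of $k$.

\begin{lemma}\label{lem.flow}
For $\theta\in\Omega$ and $\|J\|\le\ell^{0.45}$, there are a complex configuration $\Theta_J(\theta)$ and a number $D_J(\theta)$, both holomorphic in $J$, with the following properties.
\begin{enumerate}
\item $X\circ\Theta_J=X-\delta(J)$.
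\item Each eigenangle moves by at most $1/2m$, and the displacements have absolute sum at most $C\|J\|/m$. Also $|\log D_J|\le CB\|J\|$.
\item If $J$ is real valued, then so is $\Theta_J$, and for every function $H$ of the eigenvalues,
\[ \E H=\E[1_\Omega(H\circ\Theta_J)D_J]+O(e^{-c\ell^{1.04}}\|H\|_2). \]
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a de la Vall\'ee Poussin kernel $V$. This is real and even, has degree at most $1.1m$, and satisfies $\hat V(k)=1$ for $|k|\le m$ and $\|V\|_1\le C$. Fix $\theta^0\in\Omega$. Consider the complex configurations $\theta$ with $\max|\theta_j-\theta_j^0|\le1/2m$ and $\sum|\theta_j-\theta_j^0|\le B/m$. For these, put
\[ \mu_\pm(x)=\sum_{k=1}^{4m}\sum_je^{\pm ik(\theta_j-x)},\qquad\mu=\mu_++\mu_-. \]
Then $\|\mu_\pm\|_\infty\le CBm=o(n)$. For a trigonometric polynomial $g$ of degree $O(m)$, the bound on the number of eigenvalues in short arcs, subharmonicity, and Bernstein's inequality give
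\begin{equation}\label{eq.mz}
\sum_j|g(\theta_j)|\le Cn\|g\|_1.
\end{equation}

The operator $\psi\mapsto V*(\mu\psi)$ has norm $o(n)$ on $L^1$ and on $L^\infty$. Hence the equation
\begin{equation}\label{eq.psi}
n\psi+V*(\mu\psi)=J
\end{equation}
has a unique solution. It has degree at most $1.1m$, is holomorphic in $(\theta,J)$, and satisfies $\|\psi\|_1\le2\|J\|/mn$. It is odd in case (O). Let $\Theta_J$ be the time one map of the flow $\dot\theta_j=-\psi(\theta_j)$. We have $|\psi(\theta_j)|\le C\|J\|/n$, and $\sum|\psi(\theta_j)|\le C\|J\|/m$ by \eqref{eq.mz}. So the flow stays in the region above, and the displacement bounds in (2) hold. For $|k|\le m$, equation \eqref{eq.psi} says that $\sum_j\psi(\theta_j)e^{ik\theta_j}=\hat J(-k)$. This gives (1).

Let $\log D_J$ be the integral along the flow of the divergence of this vector field with respect to the Weyl measure. In case (U), the divergence is, up to sign,
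\[ i\int\psi\cdot\big(n\mu_++\mu_+^2-n\mu_--\mu_-^2\big)\frac{dx}{2\pi}+\sum_j(\partial_{\theta_j}\psi)(\theta_j). \]
The first term is $\sum_j\psi'(\theta_j)+\sum_{i<j}(\psi(\theta_i)-\psi(\theta_j))\cot\frac{\theta_i-\theta_j}2$, as one checks on $\psi=e^{ikx}$. It is $O(B\|J\|)$. The second term records the dependence of $\psi$ on the configuration. Differentiating \eqref{eq.psi} gives
\[ \|\partial_{\theta_j}\psi\|_\infty\le Cn^{-1}\big(m^2|\psi(\theta_j)|+m|\psi'(\theta_j)|\big), \]
so by \eqref{eq.mz} the second term is $O(\|J\|)$.

In case (O), the Weyl density is $\prod_{i<j}|e^{i\theta_i}-e^{i\theta_j}|$, taken over all eigenvalues, divided by one factor $|\sin\theta_j|$ for each free pair. So the first term is halved, and there are additional terms bounded by $C\sum_j(|\psi'(\theta_j)|+|\psi(\theta_j)\cot\theta_j|)$. Since $\psi$ is odd, $\psi\cot$ is a trigonometric polynomial with $L^1$ norm at most $Cm\|\psi\|_1$. The additional terms are therefore $O(\|J\|)$. This proves (2).

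For real $J$, Liouville's formula gives $\E[1_{\Theta_J(\Omega)}H]=\E[1_\Omega(H\circ\Theta_J)D_J]$. The reverse flow changes $\sum_{k\le j}y_ke^{ikx}$ by at most $C\|J\|j^2/m$. Thus $\Theta_J(\Omega)\supseteq\Omega(B/2)$, and (3) follows from \eqref{eq.bad}.
\end{proof}

For a function $H$ that is holomorphic in the eigenangles, put
\[ W(J,H)=1_\Omega\,(H\circ\Theta_J)\,D_J\,\frac{\gamma(X)}{\gamma(X-\delta(J))}. \]
The last factor is $\exp O(B\|J\|+\|J\|^2)$ on $\Omega$. By Lemma \ref{lem.flow}(2), the map $\Theta_J$ changes a form $L^\hi_{w,z}$ as in Lemma \ref{lem.local}(1) by $O(\|J\|)$. Consequently, if $H$ is a product of at most two factors $\wick{\exp(aL^\hi_{w,z})}$ with $|a|\le1$ and $|w|,|z|^{-1}\le e^{-1/m}$, then
\begin{equation}\label{eq.W}
|W(J,H)|\le\exp(C\ell^{0.97})=n^{o(1)}.
\end{equation}

If $w=e^{ia}$ and $z=e^{ib}$ are close, choose $a,b$ with $a-b$ small and let $J_{z,w}=\int_a^bV(\cdot-x)\,dx$. In case (O), subtract from this its reflection. Then $\delta(J_{z,w})=\delta_z-\delta_w$ on $X$. Integrating along a path that passes through the real axis gives
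\[ \|J_{z,w}\|\le C(\ell^{0.2}+e^{1.1s})\le C\ell^{0.44}. \]
We will also need the identity
\begin{equation}\label{eq.swap}
R^\lo_{w,z}(X-\delta_z+\delta_w)\,\frac{\gamma(X-\delta_z+\delta_w)}{\gamma(X)}=R^\lo_{z,w}(X).
\end{equation}
On $|w|=|z|=1$, both sides are exponentials of affine functions with the same linear part and with $\gamma$-mean $1$. The general case follows by analytic continuation.

\section{The logarithmic derivative}\label{s.score}

In this section we move the contours. We first obtain an upper bound (Corollary \ref{cor.crude}). We then apply that bound to the integrand of the same formula, which yields the main term (Theorem \ref{thm.score}).

\subsection{Moving the contours}
We choose
\[ \kappa(\zeta)=\Big(\frac1h\sum_{j=0}^{h-1}\zeta^{-j}\Big)^q,\qquad h=\lceil20m\ell^{-0.2}\rceil,\quad q=\lceil\ell^{1.1}\rceil. \]
Its degree is $O(m\ell^{0.9})$, which is less than $n$. For $e^{-3s/m}\le|\zeta|\le1$, summing the geometric series gives
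\begin{equation}\label{eq.kappa}
|\kappa(\zeta)|\le n^{o(1)},\qquad\text{and}\qquad|\kappa(\zeta)|\le e^{-\ell^{1.1}}\ \text{ if }\ |\arg\zeta|\ge\ell^{0.2}/m.
\end{equation}

\begin{proposition}\label{prop.contour}
Let either $t=s/2$ and $Q$ be admissible, or $t=s$ and $Q=1$. Let $F$ be tame and $\|\varphi\|_t\le1$. Up to a negligible error, $\cA(\varphi,QF)$ equals
\[ \oint_{|w|=e^{-t/m}}\int_{\Gamma_w}\varphi(w)w^nK(w/z)\,\omega(w,z)\,Q_{w,z}\,\E\big[W(J_{z,w},QR^\hi_{w,z})\,R^\lo_{z,w}\,e^{-i\alpha}F\big]\frac{dz}{2\pi iz}. \]
Here $\Gamma_w$ is the arc $|z|=e^{(t-1)/m}$, $|\arg(w/z)|\le\ell^{0.2}/m$, and $Q_{w,z}=Q(y+\delta_z-\delta_w)/Q(y)$ is a bounded scalar.
\end{proposition}
\begin{proof}
Take $r=1-e^{-\ell^{1.03}}$, so that $\cA-\cA_r$ is negligible. For $w,z$ on the unit circle, the random variable in $\cA_r$, multiplied by $\omega(rw,z)/(1-rw/z)$, has $L^2$ norm at most $e^{C\ell^{1.03}}$. By \eqref{eq.kappa}, we may therefore restrict to $|\arg(w/z)|\le\ell^{0.2}/m$. By Lemma \ref{lem.flow}(3) with $J=J_{z,w}$, we may then replace the integrand by the value at $x=rw$ of
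\begin{equation}\label{eq.integrand}
\varphi(w)w^nK(x/z)\,\omega(x,z)\,Q_{w,z}\,\E\big[1_\Omega\,\big((R_{x,z}Q)\circ\Theta_J\big)\,D_J\,e^{-i\alpha}F(X)\big].
\end{equation}
The argument of $F$ no longer depends on $w$ or $z$.

Fix $\zeta=w/z$ and expand \eqref{eq.integrand} as a Laurent series in $x$ about $0$. Its coefficients are holomorphic in $w$ for $e^{-t/m}\le|w|\le1$. The series converges uniformly at $x=rw$ when $|w|=1$, since all its nonzero poles are then on the unit circle. It also does so when $|w|=e^{-t/m}$, since the poles then have modulus at least $\min(|z|,e^{-1/2m})=|w|$. Working term by term, we may move the $w$-contour to $|w|=e^{-t/m}$.

Now fix $w$ and move the arc in $z$ outwards to $\Gamma_w$. No poles are crossed. We claim that $|R_{x,z}\circ\Theta_J|\le n^C$ on $\Omega$, for $x$ within $c/m$ of $w$ and $z$ on $\Gamma_w$ or on one of the two radial sides. For $|z|\ge e^{1/m}$ this follows from Lemma \ref{lem.local}, because $\Theta_J$ changes $L^\lo_{x,z}$ by $O(e^s\|J\|)$ and $L^\hi_{x,z}$ by $O(\|J\|)$. Otherwise, let $z'$ be the point of modulus $e^{(s+3)/m}$ on the ray through $z$. Every perturbed eigenvalue is nearer to $z$ than to $z'$, so
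\[ |E^*(z)|\le e^{(2s+3)u}|E^*(z')|\le n^C|E^*(z')|. \]
The claim follows.

By the claim and \eqref{eq.kappa}, the radial sides contribute negligibly. By the claim and Cauchy's estimate, we may replace $x=rw$ by $x=w$ on $\Gamma_w$. Finally, rewrite $R^\lo_{w,z}\circ\Theta_J$ using \eqref{eq.swap}.
\end{proof}

\begin{corollary}\label{cor.crude}
Under the same hypotheses, up to a negligible error,
\[ |\E[\cC(\varphi)(QF)]|\le n^{1+o(1)}e^{-tu}\,\E|F|. \]
\end{corollary}
\begin{proof}
On the contour we have $|w^n|=e^{-tu}$, and the integral of $|K(w/z)|$ over $\Gamma_w$ is $n^{o(1)}$. Apply \eqref{eq.exact}, \eqref{eq.W}, and Lemma \ref{lem.local}.
\end{proof}

\subsection{The main term}
In this subsection we assume $u\log u\sim\ell$, so that $e^{-su}=n^{-0.4+o(1)}$.

\begin{lemma}\label{lem.one}
Let $|w|=e^{-s/m}$ and $|z|=e^{(s-1)/m}$. Let $F$ be tame and $\|J\|\le C\ell^{0.44}$. Up to a negligible error,
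\[ \big|\E[W(J,R^\hi_{w,z})F]-\E F\big|\le n^{-0.2+o(1)}\E|F|. \]
\end{lemma}
\begin{proof}
First let $J$ be real, and allow $\|J\|\le\ell^{0.45}$. For $0\le\tau\le1$ put
\[ F_\tau(X)=F(X+\tau\delta(J))\frac{\gamma(X+\tau\delta(J))}{\gamma(X)},\qquad\Phi_\tau=\wick{e^{\tau L^\hi_{w,z}}}\,F_\tau. \]
The function $F_\tau$ is tame. By Lemma \ref{lem.flow}(3) and \eqref{eq.W}, up to negligible errors,
\[ \E\Phi_1=\E[W(J,R^\hi_{w,z})F],\qquad\E|F_\tau|\le n^{o(1)}\E|F|. \]
Differentiating gives $\partial_\tau\Phi_\tau=\cC(\varphi)\Phi_\tau$, where
\[ \varphi(x)=ia\sum_{|k|\le m}\hat J(k)x^k-\sum_{k>m}\frac{w^kx^{-k}+z^{-k}x^k}{k}. \]
Here $a=1$ in case (U) and $a=1/2$ in case (O). We have $\|\varphi\|_{s/2}\le n^{-1+o(1)}$. For the first sum this follows from the $L^1$ norm of the Dirichlet kernel and Bernstein's inequality, and for the second from summation by parts. Corollary \ref{cor.crude} with $t=s/2$ now bounds $\E\Phi_1-\E\Phi_0$ as required.

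For complex $J$, consider $f(\tau)=\E[W(\Re J+\tau\Im J,R^\hi_{w,z})F]-\E F$. This is holomorphic on the disc $|\tau|\le c\ell^{0.01}$. By \eqref{eq.W} it is at most $n^{o(1)}\E|F|$ there, and it satisfies the required bound on the real diameter. Seen from $\tau=i$, this diameter has harmonic measure $1-o(1)$ in the upper half disc. The two constants theorem gives the required bound for $f(i)$.
\end{proof}

\begin{theorem}\label{thm.score}
Let $\varphi=\sum_{0<|k|\le m}\varphi_kw^k$ satisfy $\|\varphi\|_s\le1$, and let $F$ be tame. Up to a negligible error,
\[ \Big|\E[\cC(\varphi)F]-\E\Big[F\sum_kk\varphi_k\partial_{-k}\Xi\Big]\Big|\le n^{0.4+o(1)}\E|F|. \]
\end{theorem}
\begin{proof}
Use Proposition \ref{prop.contour} with $t=s$. Apply Lemma \ref{lem.one} to the tame function $R^\lo_{z,w}e^{-i\alpha}F$ in order to replace $W$ by $1$. By Lemma \ref{lem.local} and \eqref{eq.bad}, this costs $n^{-0.4-0.2+1+o(1)}\E|F|$ plus a negligible amount. By \eqref{eq.kappa}, we may then complete $\Gamma_w$ to a circle.

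The function $z\mapsto\omega(w,z)R^\lo_{z,w}$ is holomorphic inside this circle, and $K(w/z)-1/(1-w/z)$ is a polynomial in $z$ without constant term. So Cauchy's formula evaluates the integral in $z$. Within the stated error,
\[ \cA(\varphi,F)=\E\Big[Fe^{-i\alpha}\oint_{|w|=e^{-s/m}}\varphi(w)w^n\omega(w,w)Y(w)\Big]. \]
In case (U) we have $k\partial_{-k}Y=w^kY$. So the two terms of \eqref{eq.exact} give the derivatives of $e^{-i\alpha}S$ and of its conjugate. In case (O) we have $k\partial_{-k}Y=(w^k-w^{-k})Y$, and $\omega(w,w)Y(w)$ has real Laurent coefficients. So the two terms give the contributions of $w^k$ and of $-w^{-k}$.
\end{proof}

\section{The density}\label{s.density}

In this section we integrate Theorem \ref{thm.score}. Its error term is small enough only in the directions $y_k$ with $k$ nearly as large as $m$. We therefore condition on the lower traces, whose law is Gaussian by Corollary \ref{cor.crude}.

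\subsection{Two lemmas}
We use real coordinates in which $(y_1,\ldots,y_m)$ is standard Gaussian under $\gamma$. Write $X=(X',\xi)$, where $\xi$ consists of the coordinates belonging to some set of indices $k$. In case (U), the angle $\alpha$ is part of $X'$. For a real vector field $\mathbf Z(X)$ in the $\xi$-directions, we have
\begin{equation}\label{eq.stein}
\mathbf Z\cdot\xi-\operatorname{div}_\xi\mathbf Z-\mathbf Z\cdot\nabla_\xi H=\sum_k\big(c_kF_k-|k|F_k\partial_{-k}H\big).
\end{equation}
Here the $F_k$ are linear combinations of the components of $\mathbf Z$ with $\sum|k||F_k|^2=|\mathbf Z|^2$, and $|k|$ runs over the chosen indices.

\begin{lemma}\label{lem.stein}
Let $H(X)$ be smooth and real. Suppose that $\|\nabla^2_\xi H\|_{\mathrm{op}}\le1/2$, and that $\nabla_\xi H$ is $n^2$-Lipschitz in $X$. Suppose that the Haar expectation of \eqref{eq.stein} is $O(\eta)$ for all tame fields with $|\mathbf Z|\le1$. Then the law of $X$ is within $O(\eta+n^{-5})$ in total variation of the following law: $X'$ has its Haar distribution, and given $X'$, the vector $\xi$ has density proportional to $e^{H-|\xi|^2/2}$.
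\end{lemma}
\begin{proof}
Convolve the law of $X$ with a product of smooth bumps of width $n^{-11}$, and call the resulting density $p$. Each shift in the support of the bump is $\delta(J)$ for a real current with $\|J\|\le n^{-8}$. By Lemma \ref{lem.flow}, the convolution changes the law by $O(n^{-5})$.

Let $\nu=e^{-\mathcal W}d\xi$ be the conditional law in the statement, so that $\nabla_\xi^2\mathcal W\ge1/2$. For such a measure, the isoperimetric inequality of \cite{BL} implies
\[ \int\Big|f-\int f\,d\nu\Big|\,d\nu\le C\int|\nabla f|\,d\nu \]
with an absolute constant $C$. Apply this to $f=pe^{\mathcal W}$ and integrate over $X'$. The distance in question is then at most $O(n^{-5})$ plus a constant times
\[ \int|\nabla_\xi p+p\nabla_\xi\mathcal W|=\sup_{|\mathbf Z|\le1}\int p\,(\mathbf Z\cdot\nabla_\xi\mathcal W-\operatorname{div}_\xi\mathbf Z). \]
Move the convolution from $p$ onto $\mathbf Z$. This makes $\mathbf Z$ tame, and it costs $O(n^{-5})$ by the Lipschitz hypothesis. What remains is the Haar expectation of \eqref{eq.stein}.
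\end{proof}

The next lemma is a variant of Chatterjee's second order Poincar\'e inequality \cite{Ch}.

\begin{lemma}\label{lem.clt}
Let $H$ be a smooth real function of a standard Gaussian vector, with $|\nabla H|\le A$ and $\|\nabla^2H\|_{\mathrm{op}}\le\epsilon$. For bounded real $t$,
\[ \log\E_\gamma e^{tH}=t\,\E_\gamma H+\tfrac12t^2\Var_\gamma H+O(\epsilon A^2). \]
\end{lemma}
\begin{proof}
Let $P_\tau$ be the Ornstein--Uhlenbeck semigroup, and put
\[ T=\int_0^\infty e^{-\tau}\nabla H\cdot P_\tau\nabla H\,d\tau. \]
Then $\operatorname{Cov}_\gamma(H,f(H))=\E_\gamma[Tf'(H)]$, so $\E_\gamma T=\Var_\gamma H$. Also $T$ is $2\epsilon A$-Lipschitz. The derivative of $\log\E_\gamma e^{tH}$ is $\E_\gamma H+t\,\E_tT$, where $\E_t$ denotes the law tilted by $e^{tH}$. By the Gaussian logarithmic Sobolev and transport inequalities, this law is within Wasserstein distance $|t|A$ of $\gamma$. Hence $\E_tT=\Var_\gamma H+O(\epsilon A^2)$.
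\end{proof}

\subsection{The conditional variance}
For the rest of this section, assume that $u\log u\sim\ell$ and $v_{n,m}\to v\in(0,\infty)$. Put $m_0=\lfloor n^{0.98}\rfloor$, and let $\xi$ consist of the coordinates with $m_0<k\le m$. Let $v'=2v$ in case (U) and $v'=v$ in case (O).

\begin{lemma}\label{lem.variance}
In $\gamma$-probability, $\E_\gamma[\Xi\mid X']\to0$ and $\E_\gamma[\Xi^2\mid X']\to v'$.
\end{lemma}
\begin{proof}
Factor $Y=Y_0Y_1$ according to $k\le m_0$ and $k>m_0$. Write
\[ A(w)=\omega(w,w)Y_0(w)=\sum_jA_jw^j\qquad(0<|w|<1). \]
Put $\tilde A=A$ in case (U), and $\tilde A=(Y_0-1)/(1-w^2)$ in case (O). Since $Y_0(\pm1)=1$ in case (O), the function $\tilde A$ is holomorphic for $w\ne0$ in both cases. Cauchy's estimate gives
\[ \|\tilde A_j\|_{L^2(\gamma)}\le n^Ce^{-|j|/m_0}. \]
We have $A_j=\tilde A_j$ for $j<0$, and $|A_j-\tilde A_j|\le1$ for all $j$. In particular, $\E_\gamma[S\mid X']=A_{-n}$ is negligible in $L^2(\gamma)$.

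Put $g(\zeta)=\sum_{m_0<k\le m}(\zeta^k+\zeta^{-k})/k$, and write $e^{g}=\sum b_j\zeta^j$. The coefficients $b_j$ are nonnegative. Evaluating at $\zeta=u^{1/m}$ gives
\begin{equation}\label{eq.tail}
\sum_{j\ge n-4m}b_j\le u^{4-u}(m/m_0)^2e^{Cu}=n^{1+o(1)}m_0^{-2}.
\end{equation}
Differentiating $e^g$ gives $jb_j=\sum_{m_0<k\le m}(b_{j-k}-b_{j+k})$. With \eqref{eq.tail}, this shows that $b_j\le n^{o(1)}m_0^{-2}$ for $j\ge n-3m$. Subtracting consecutive recursions then shows that $|b_{j+1}-b_j|\le n^{-1+o(1)}m_0^{-2}$ for $j\ge n-2m$. Only the indices $|j|\le m_0\ell^2$ contribute non-negligibly to the following sum, so
\begin{equation}\label{eq.parseval}
\sum_j|\tilde A_j|^2b_{n+j}=\big(b_n+o(m_0^{-2})\big)\oint|\tilde A|^2
\end{equation}
up to an error that is negligible in $L^1(\gamma)$. Let $a=\exp\sum_{k\le m_0}1/k$, so that $a\asymp m_0$.

\emph{Case (U).} On the unit circle $|\tilde A|=a$, and
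\[ \E_\gamma[Y_1(w)\overline{Y_1(w')}]=e^{g(w/w')},\qquad\E_\gamma[Y_1(w)Y_1(w')]=e^{-g(w/w')}. \]
So $\E_\gamma[|S|^2\mid X']$ is the left side of \eqref{eq.parseval}, which is $a^2b_n+o(1)$ in $L^1(\gamma)$. Since $\E_\gamma|S|^2=v_{n,m}$, we obtain $a^2b_n\to v$. Next, $\E_\gamma[S^2\mid X']$ is a combination of the products $A_{-n-j}A_{-n+j}$, with coefficients of absolute sum at most $e^{g(1)}\le n$. One of the two indices is at most $-n$, so this is negligible. The claim follows.

\emph{Case (O).} Integrating over $|w|=|w'|=e^{-s/m}$, we have
\[ \E_\gamma[S^2\mid X']=\oint\!\!\oint A(w)A(w')(ww')^ne^{g(ww')-g(w/w')}. \]
Write the exponential as
\[ e^{g(ww')}+(e^{-g(w/w')}-1)+(e^{g(ww')}-1)(e^{-g(w/w')}-1). \]
The second term is negligible, as in case (U).

For the third term, note that on $|\log|\zeta||\le2s/m$ we have
\[ |g(\zeta)|\le2\log(m/m_0)+Ce^{2s},\qquad|g(\zeta)|\le\frac{Ce^{2s}}{m_0|\arg\zeta|}. \]
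Hence $\oint|e^{\pm g}-1|\le n^{0.04+o(1)}/m_0$ on the relevant circles. Also $\|A(w)\|_{L^2(\gamma)}\le Cn$ and $|ww'|^n=n^{-0.8+o(1)}$. So the third term has $L^1(\gamma)$ norm at most $n^{-0.68+o(1)}$.

The first term gives $\sum A_j^2b_{n+j}$. By \eqref{eq.tail}, replacing $A_j$ by $\tilde A_j$ changes the square root of this sum by $o(1)$. On the unit circle, put $d=|1-w^2|$. For $d\ge1/m_0$ we have $|Y_0|=ad(1+O(1/m_0d))$, and for $d\le1/m_0$ we have $\E_\gamma|Y_0-1|^2\le Cm_0^2d^2$. Therefore $a^{-2}\oint|\tilde A|^2\to1$ in $L^1(\gamma)$. We conclude by \eqref{eq.parseval}, since $a^2b_n\to v$.
\end{proof}

\subsection{Integration}

\begin{theorem}\label{thm.density}
Under $\gamma$, the variable $\Xi$ converges in law to $\sqrt{v'}N$. The law of $X$ is within $o(1)$ in total variation of a probability measure $\rho\gamma$ such that $\log\rho-(\Xi-v'/2)\to0$ in $\gamma$-probability.
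\end{theorem}
\begin{proof}
\emph{The lower traces.} Apply Corollary \ref{cor.crude} with $t=s$ and $\varphi=w^k$, and with $m$ replaced by $m_1=\lfloor m/10\rfloor$. For $0<|k|\le m_1$ and tame $F$ with $|F|\le1$, it gives $|\E[c_kF]|\le n^{-3+o(1)}$. Now apply Lemma \ref{lem.stein} with this cutoff, with $H=0$, and with all indices $k\le m_1$. Since $\alpha$ is uniform in case (U), the variables up to $m_1$ are within $n^{-2+o(1)}$ of $\gamma$ in total variation. As $m_0\le m_1$, the same holds for $X'$.

\emph{Truncation.} Fix a smooth function $\chi$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Define $\tilde S$ by inserting the factor $\chi(\ell^{-0.95}\Re L^\lo_{w,w})$ in the integral for $S$ over $|w|=e^{-s/m}$. Define $\tilde\Xi$ from $\tilde S$ as before. By Lemma \ref{lem.local}(2), $\Xi$ and $\tilde\Xi$ agree on $\Omega$, together with their gradients. Under $\gamma$, the form $\Re L^\lo_{w,w}$ has variance $O(\ell^{0.8})$, so $\Xi-\tilde\Xi$ is negligible in $L^2(\gamma)$.

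By Lemma \ref{lem.local}(3), the integrand of $\tilde S$ is a function of $L^\lo_{w,w}$ whose derivatives of order at most two are bounded by $n^{0.6+o(1)}$. For a unit vector in the $\xi$-directions, Parseval's identity bounds $\oint|L^\lo_{w,w}|^2$ by $Ce^{2s}/m_0$. Hence, everywhere,
\begin{equation}\label{eq.derivs}
|\nabla_\xi\tilde\Xi|\le n^{0.11+o(1)},\qquad\|\nabla_\xi^2\tilde\Xi\|_{\mathrm{op}}\le n^{-0.38+o(1)}.
\end{equation}
The same argument with $1$ in place of $m_0$ shows that $\nabla_\xi\tilde\Xi$ is $n$-Lipschitz in $X$.

\emph{The upper traces.} Let $\mathbf Z$ be a tame field in the $\xi$-directions with $|\mathbf Z|\le1$, and let $F_k$ be as in \eqref{eq.stein}. For real $x$ put
\[ \varphi^x(w)=\sum_{0<|k|\le m}e^{-ikx}w^k,\qquad F^x=\sum_k\sgn(k)F_ke^{ikx}. \]
Then $\|\varphi^x\|_s\le n^{o(1)}$. At every point $X$, the average of $|F^x|$ over $x$ is at most $(\sum|F_k|^2)^{1/2}\le m_0^{-1/2}$. Apply Theorem \ref{thm.score} to $\varphi^x$ and $F^x$, and average over $x$. This shows that \eqref{eq.stein}, with $H=\Xi$, has Haar expectation at most $n^{0.4+o(1)}m_0^{-1/2}=n^{-0.09+o(1)}$. By \eqref{eq.bad}, the same is true with $H=\tilde\Xi$.

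Lemma \ref{lem.stein} and the first step now show that the law of $X$ is within $o(1)$ of $\rho\gamma$, where
\[ \rho=e^{\tilde\Xi}\big/\E_\gamma[e^{\tilde\Xi}\mid X']. \]
Finally, apply Lemma \ref{lem.clt} conditionally on $X'$. By \eqref{eq.derivs}, its error term is $n^{-0.16+o(1)}$. With Lemma \ref{lem.variance}, this gives $\E_\gamma[e^{t\tilde\Xi}\mid X']\to e^{t^2v'/2}$ in probability, for each real $t$. Both assertions follow.
\end{proof}

\section{The profile}\label{s.profile}

In this section we estimate $v_{n,m}$ and complete the proofs of the results in the introduction.

\subsection{The variance parameter}

\begin{lemma}\label{lem.v}
If $u=n/m\to\infty$ and $u\le\ell^2$, then
\[ v_{n,m}\sim\frac{e^{2\gamma_0}\,m}{\sqrt{2\pi u}}\,e^{-I(u)}. \]
Consequently $m_*=(\log\ell-1+o(1))n/\ell$. If $m=m_*(1+(t+o(1))/\ell)$, then $v_{n,m}$ and $v_{n+2,m}$ both tend to $e^t$.
\end{lemma}
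\begin{proof}
The maximum defining $I(u)$ is attained where $2(\cosh b-1)/b=u$. Thus $e^b\sim ub$, $I'(u)=b$, and $I(u)=u(b-1+o(1))$. Let $T=\sum_{0<|k|\le m}kN_k$, where the $N_k$ are independent Poisson variables of means $e^{kb/m}/|k|$. Then
\[ v_{n,m}=\exp\Big(\sum_{k\le m}\frac{2\cosh(kb/m)}k-bu\Big)\mathbb P(T=n)\sim e^{2\gamma_0}m^2e^{-I(u)}\,\mathbb P(T=n). \]
The variable $T$ has mean $n+O(e^b)$ and variance asymptotic to $um^2$, and its jumps are at most $m$. So $(T-n)/(m\sqrt u)$ is asymptotically standard Gaussian.

The characteristic function of $T$ has modulus
\[ \exp\Big(-\sum_{k\le m}\frac{2\cosh(kb/m)}{k}(1-\cos kx)\Big). \]
For $|x|\le\pi/m$, this is at most $e^{-cum^2x^2}$. For $\pi/m\le|x|\le\pi$, it is at most $C(mx)^{-2}e^{-c\sqrt u}$. To see the latter, write $2\cosh=2+(2\cosh-2)$, and keep only the terms $k>m/2$ in the second part. Fourier inversion now gives $\mathbb P(T=n)\sim1/(m\sqrt{2\pi u})$, which proves the first claim.

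At $u=u_*$ we have $u(b-1+o(1))=\ell+O(\log\ell)$. Hence $ub\sim\ell$ and $b=\log\ell+o(1)$, which gives the formula for $m_*$. The asymptotic expression for $v_{n,m}$ equals $1$ at $u=u_*$. Its logarithm, as a function of $\log m$, has derivative asymptotic to $ub\sim\ell$. Replacing $n$ by $n+2$ changes $I(u)$ by $O(b/m)$. The last claim follows.
\end{proof}

\subsection{Proofs of the main results}\label{ss.proofs}

\begin{proof}[Proof of Theorem \ref{main.density}]
The coefficient $v_{n,m}$ is nondecreasing in $m$. So if $v_{n,m}\to v\in(0,\infty)$, then Lemma \ref{lem.v} forces $m=m_*(1+O(1/\ell))$. Hence $u\log u\sim\ell$, and Theorem \ref{thm.density} applies. The true density differs from $\rho$ by $o(1)$ in $L^1(\gamma)$, and $\log\rho$ is tight. This gives the two formulas for the density.

In case (O) we have $S=\varepsilon\Xi$, so the limit law of $S$ follows. In case (U), the substitution $y_k\mapsto e^{ikx}y_k$ preserves $\gamma$ and multiplies $S$ by $e^{inx}$. So $2\Re(e^{-ia}S)$ has the same law as $\Xi$ for every fixed real $a$. The Cram\'er--Wold device shows that $S$ converges in law to $\sqrt v\,Z$.
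\end{proof}

\begin{proof}[Proof of Theorem \ref{main.profile} and Corollary \ref{main.window}]
First suppose that $v_{n,m}\to v\in(0,\infty)$. The total variation distance between $\rho\gamma$ and $\gamma$ is $\E_\gamma(1-\rho)_+$. By Theorem \ref{thm.density}, it converges to
\[ \E\big(1-e^{\sqrt{v'}N-v'/2}\big)_+=\operatorname{erf}(\sqrt{v'/8}). \]
This gives the limit for $SO$, and also for $\Sp$ because $v_{n+2,m}\to v$. It gives the limit for $SU$ as well. Indeed, the conditional laws of $(y_1,\ldots,y_m)$ given $\det M$ are rotations of the law for $SU(n)$, so they all lie at distance $d_{SU}(n,m)$ from $\gamma$.

For $O(n)$ we average over $\varepsilon$, which gives the density $e^{-v/2}\cosh S+o(1)$. For $U(n)$ we average over $\alpha$. The densities $\rho$ have mean $1$ and converge in law to a variable of mean $1$, so they are uniformly integrable. Therefore $\rho-e^{\Xi-v}\to0$ in $L^1(\gamma)$ on each event $|S|\le C$. The averaged density is thus $e^{-v}I_0(2|S|)+o(1)$ in probability. In every case, we conclude that $d_G(n,m)\to\cF_G(v)$.

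Both $d_G(n,m)$ and $v_{n,m}$ are nondecreasing in $m$. By Lemma \ref{lem.v}, every $v\in(0,\infty)$ is the limit of $v_{n,m}$ along some sequence $m=m(n)$. The function $\cF_G$ is continuous, takes values in $(0,1)$ for $v>0$, and has limits $0$ and $1$ at $0$ and $\infty$. Comparison with these sequences shows that $d_G(n,m)\to0$ if $v_{n,m}\to0$, and that $d_G(n,m)\to1$ if $v_{n,m}\to\infty$.

Every sequence $m(n)$ has a subsequence along which $v_{n,m}$ converges in $[0,\infty]$. This proves Theorem \ref{main.profile}. Corollary \ref{main.window} follows from it, Lemma \ref{lem.v}, and monotonicity.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AT} R. Arratia and S. Tavar\'e, The cycle structure of random permutations, \emph{Ann. Probab.} 20 (1992).
\bibitem{BDS} J. Baik, P. Deift, and E. Strahov, Products and ratios of characteristic polynomials of random Hermitian matrices, \emph{J. Math. Phys.} 44 (2003).
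\bibitem{BL} D. Bakry and M. Ledoux, L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator, \emph{Invent. Math.} 123 (1996).
\bibitem{BE} E. Basor and T. Ehrhardt, Determinant computations for some classes of Toeplitz--Hankel matrices, \emph{Oper. Matrices} 3 (2009).
\bibitem{BO} A. Borodin and A. Okounkov, A Fredholm determinant formula for Toeplitz determinants, \emph{Integral Equations Operator Theory} 37 (2000).
\bibitem{Ch} S. Chatterjee, Fluctuations of eigenvalues and second order Poincar\'e inequalities, \emph{Probab. Theory Related Fields} 143 (2009).
\bibitem{CJ} K. Courteaut and K. Johansson, Multivariate normal approximation for traces of orthogonal and symplectic matrices, arXiv:2103.03791.
\bibitem{CJL} K. Courteaut, K. Johansson, and G. Lambert, From Berry--Esseen to super-exponential, arXiv:2204.03282.
\bibitem{DS} P. Diaconis and M. Shahshahani, On the eigenvalues of random matrices, \emph{J. Appl. Probab.} 31A (1994).
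\bibitem{DSt} C. D\"obler and M. Stolz, Stein's method and the multivariate CLT for traces of powers on the classical compact groups, arXiv:1012.3730.
\bibitem{Howe} S. Howe, Random matrix statistics and zeroes of $L$-functions via probability in $\lambda$-rings, arXiv preprint (2024).
\bibitem{Irfan} A. Irfan, On trace averages and sharp asymptotics for powers of Haar-unitary matrices, arXiv:2610.32570.
\bibitem{J} K. Johansson, On random matrices from the compact classical groups, \emph{Ann. of Math.} 145 (1997).
\bibitem{JL} K. Johansson and G. Lambert, Multivariate normal approximation for traces of random unitary matrices, arXiv:2002.01879.
\bibitem{Rains} E. Rains, Images of eigenvalue distributions under power maps, \emph{Probab. Theory Related Fields} 125 (2003).
\end{thebibliography}

\end{document}
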